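\documentclass[twoside]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmem}{t_{\mathrm{mem}}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\title{PERMANENT MEMORY OF THE ISING CHAIN IN~A~TIME~DEPENDENT~FIELD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We settle, in the negative, the positive rates problem for attractive
nearest neighbor spin systems on $\Z$ whose rates may depend on space
and time. In a suitable bounded deterministic field, the Glauber
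dynamics of the Ising chain keeps one bit forever at all sufficiently
low temperatures. On $n$ sites a bit can be kept for time
$n^{\beta/10}$, whereas every system of this class forgets its
initial state in quasi-polynomial time.
\end{abstract}

{\small {\bf AMS subject classification.} 60K35; 82C20; 82C26; 60J27}

\section{Introduction}

A large system of noisy components may be able to remember its past
although each component forgets its own. The standard example is a
ferromagnet in two or more dimensions. In dimension one an island of
the wrong phase has a boundary of bounded size, and a spin at this
boundary cannot tell on which side the island lies. This observation
led to the positive rates conjecture: a one-dimensional system with
local interaction, in which all transitions have rates bounded away
from zero, should forget its initial state, see \cite{Lig85,Gray01}.
G\'acs \cite{Gacs86,Gacs01} disproved the conjecture by means of an
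automaton with a very large alphabet. It remains a basic problem to
understand for which simple classes of systems the conjecture is true.

In this paper we study the classical class of attractive spin systems
with two states and nearest neighbor interaction. Following work of
Liggett \cite{Lig78}, Gray \cite{Gray82} proved the conjecture in
this class for rates which are constant in time and periodic in
space. In the opposite direction, Cirel'son \cite{Cir} had shown
that a one-dimensional medium can store a bit if its rule is allowed
to vary in space and time. In the modern account \cite{BDL}, his
automaton is a concatenation of majority votes and exchanges of
adjacent bits, and its lifetime is a stretched exponential of the
length. The exchanges serve to interleave different copies of the
bit. Attractive nearest neighbor spin flips cannot perform an
exchange. This is the order property behind Gray's proof, and it
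corresponds to the absence of monotone planar crossovers in circuit
theory \cite{McC}. Thus neither result tells whether the class
considered by Gray still forgets when homogeneity is dropped. As far
as we know, this question has been open even for the kinetic Ising
chain of Glauber \cite{Gla} in an external field.

Related questions have recently been raised for driven magnets. Stahl
and Lake \cite{SL} ask for simple mechanisms of one-dimensional
memory. They argue that two Ising chains sliding past each other have
a memory time $\exp(O(\beta^2))$ at inverse temperature $\beta$, which
is long but bounded in the length of the chains. Stahl, Lake and
Khemani \cite{SLK} simulate arbitrary probabilistic cellular automata
by time dependent Hamiltonians, using several layers of spins and
many-body couplings.

Our aim is to show that a single Ising chain with constant coupling
is already enough. We construct a deterministic field with values
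$\pm1,\pm3$ in which the chain remembers its initial state forever
at all low temperatures (Theorem~\ref{main}). The field is
hierarchical and not periodic, and it involves no feedback. We also
show that the absence of exchanges has a price. On $n$ sites we obtain
a polynomial memory time (Theorem~\ref{lower}), and we prove that no
attractive nearest neighbor system with uniformly positive rates can
exceed $\exp(C\log^2n)$ (Theorem~\ref{upper}).

Errors are corrected in our construction by repetition and by the
formula $(a\vee b)\wedge(c\vee d)$. These devices go back to von
Neumann \cite{vN}, Moore and Shannon \cite{MS}, and Valiant
\cite{Val}, and the use of a prescribed space-time hierarchy is due to
Cirel'son. The new point is geometric. We draw arbitrarily long
reliable networks in the square lattice without any crossing,
although every lattice step is noisy. The upper bound rests on the
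left and right edges of Gray \cite{Gray82} and on his idea to apply
the noise where two edges meet. We replace translation invariance by
an induction on the number of disagreements.

We mention also the problem of broadcasting on the two-dimensional
grid \cite{MMP}. If all vertices use the same gate, the bit at the
root is always lost \cite{FS}. Proposition~\ref{wires} below shows
that noisy planar circuits of AND and OR gates behave differently when
the gates may depend on the vertex.

\section{General facts and notations}

Let $\La=\Z$ or $\La=\{1,\ldots,n\}$. The configuration space
$\{-1,+1\}^\La$ is ordered coordinatewise, and $\wedge$ denotes the
coordinatewise minimum. We often write $\pm$ for $\pm1$. The
\emph{neighborhood} of $x$ is $\{x-1,x,x+1\}\cap\La$.

A nearest neighbor spin system is a Markov process $\si_t$ in which
the spin at $x$ flips at a rate $c_t(x,\si)$ that is measurable in $t$
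and depends on $\si$ only through the neighborhood of $x$. It is
\emph{attractive} if $c_t(x,\cdot)$ is increasing on $\{\si(x)=-\}$
and decreasing on $\{\si(x)=+\}$. The rates are \emph{uniformly
positive} if, for some $\eps>0$,
\begin{equation}\label{pos}
\eps\le c_t(x,\si)\le1\qquad\text{for all }t,x,\si .
\end{equation}
We write $\PP^\si$ for the law of the process started from $\si$, and
$\mu_t^\si$ for the law of $\si_t$. The superscripts $\pm$ refer to
the two constant initial configurations.

We use the graphical construction, see \cite{Lig85}. The sites carry
independent Poisson clocks, and each ring carries an independent mark
$u$, uniform on $[0,1]$. At a ring at $(x,t)$ the spin at $x$ is set
to $+$ if $u\le p_t(x,\si)$, and to $-$ otherwise. An attractive
system satisfying \eqref{pos} is obtained with clocks of rate $2$ and
\begin{equation}\label{graph}
p_t(x,\si)=
\begin{cases}
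c_t(x,\si)/2,&\si(x)=-,\\
1-c_t(x,\si)/2,&\si(x)=+.
\end{cases}
\end{equation}
This function is increasing in $\si$ and takes values in
$[\eps/2,1-\eps/2]$. Hence copies of the process which use the same
rings and marks keep their order.

By the Markov property, the distance
$\|\mu_t^\si-\mu_t^{\si'}\|_\TV=\sup_A|\mu_t^\si(A)-\mu_t^{\si'}(A)|$
does not increase with $t$. For finite $\La$ we define the
\emph{memory time}
\[
\tmem:=\inf\Bigl\{t\ge0\Bigm|
\max_{\si,\si'}\|\mu_t^\si-\mu_t^{\si'}\|_\TV\le\tfrac14\Bigr\}.
\]

\section{Description of the model}

Let $\beta>0$, and let $h:\Z\times\R_+\to\R$ be bounded and measurable.
The Ising chain in the field $h$ has the formal energy
\[
-\sum_x\si(x)\si(x+1)-\sum_xh(x,t)\si(x).
\]
Its Glauber (heat bath) dynamics is given by clocks of rate $1$ and
\begin{equation}\label{ising}
p_t(x,\si)=\frac1{1+e^{-2\beta H}},\qquad
H=\si(x-1)+\si(x+1)+h(x,t).
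\end{equation}
On $\{1,\ldots,n\}$ we freeze the spins at $0$ and $n+1$ at arbitrary
values. The system is attractive and satisfies \eqref{pos} with
$\eps=\frac12e^{-2\beta(2+\|h\|_\infty)}$.

We first recall two cases in which the initial state is forgotten. Put
\[
d_t(x):=\PP^+(\si_t(x)=+)-\PP^-(\si_t(x)=+).
\]
This is the probability that the two extremal copies disagree at
$(x,t)$. For $h\equiv0$ the equation for the magnetization is linear
\cite{Gla}, and $d_t(x)=e^{-(1-\tanh2\beta)t}$. For a general field,
the inequality $\tanh\beta(y+1)-\tanh\beta(y-1)\le2\tanh\beta$ gives
\[
\frac{d}{dt}d_t(x)\le-d_t(x)+\bigl(d_t(x-1)+d_t(x+1)\bigr)\tanh\beta ,
\]
and therefore
\begin{equation}\label{high}
d_t(x)\le e^{-(1-2\tanh\beta)t}.
\end{equation}
So no field produces memory if $\tanh\beta<\frac12$.

From now on the field takes only the values $\pm1,\pm3$. Then $H$ is an
odd integer. We call a ring \emph{regular} if
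$e^{-2\beta}<u\le1-e^{-2\beta}$. At a regular ring the spin takes the
sign of $H$. Thus, for $g=\pm$, regular rings obey two rules:
\begin{itemize}
\item in the field $3g$ the spin becomes $g$;
\item in the field $g$ the spin becomes $g$ if and only if at least one
of the two adjacent spins equals $g$.
\end{itemize}
Our main result, Theorem~\ref{main}, can be summarized as follows.

{\em These four values can be arranged in space and time so that, for
all large $\beta$, the function $d_t$ does not tend to zero, and a bit
written on finitely many spins can be read at every later time.}

Together with \eqref{high}, this means that the driven chain has a
phase transition at a positive temperature. In Section~\ref{s:gates}
we make the chain imitate an arbitrary noisy planar circuit of AND and
OR gates. In Section~\ref{s:wires} we construct the circuit.

\section{Gates in the Ising chain}\label{s:gates}

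Consider the directed lattice with vertices $(i,j)\in\Z^2$, $i+j$ even,
and edges from $(i\pm1,j-1)$ to $(i,j)$. A \emph{circuit} is a subgraph
of this lattice in which every vertex $v$ with at least one parent is
given a sign $g(v)=\pm$. Such vertices are called \emph{gates}. The
sign $+$ stands for OR and the sign $-$ for AND. A gate with one parent
copies its input, whatever its sign is.

Fix an integer $m\ge1$ and divide $\Z$ into \emph{cells}
\[
B_k:=k(2m+2)+\{0,1,\ldots,2m+1\},\qquad k\in\Z .
\]
Within a cell we number the sites by $0,\ldots,2m+1$. The sites
$1,\ldots,2m$ form its \emph{interior}. A vertex $(i,j)$, $j\ge0$,
\emph{shows} the value $a=\pm$ if at time $16mj$ all spins in the
interiors of $B_{i-1}$ and $B_i$ equal $a$.

Let a circuit in the half-plane $j\ge0$ be given. To a gate $v=(i,j)$
we assign the \emph{brick}
\[
(B_{i-1}\cup B_i)\times\bigl(16m(j-1),\,16mj\bigr].
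\]
Different bricks are disjoint. The cell $B_{i-1}$ is an \emph{input
cell} of $v$ if $(i-1,j-1)$ is a parent of $v$ in the circuit, and $B_i$
is an input cell if $(i+1,j-1)$ is a parent. With $g=g(v)$, we define
the field in the brick in two phases.
\begin{itemize}
\item The first phase has duration $m/8$. The field is $-g$ in the
interiors of the input cells and $-3g$ at all other sites.
\item The second phase takes the remaining time. The field is $-3g$ at
the two extreme sites of $B_{i-1}\cup B_i$ and $g$ at all other sites.
\end{itemize}
Outside the bricks we put $h=1$.

We say that a list of sites \emph{rings in order} during a phase if one
can choose a ring at each of them so that the times increase along the
list. A gate is \emph{sound} if the following conditions hold in its
brick, and \emph{faulty} otherwise:
\begin{itemize}
\item[(a)] all rings are regular;
\item[(b)] every site rings during the first phase;
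\item[(c)] in each of the two cells, neither $1,\ldots,m$ nor
$2m,\ldots,m+1$ rings in order during the first phase;
\item[(d)] during the second phase the sites of the brick ring in order
from left to right, and also from right to left.
\end{itemize}

\begin{lemma}\label{gate}
The gates are faulty independently, each with probability at most
\begin{equation}\label{q}
q(m,\beta):=256m^2e^{-2\beta}+14me^{-m/8}.
\end{equation}
Let $v$ be a sound gate of sign $g$. If some parent of $v$ shows $g$,
then $v$ shows $g$. If all parents of $v$ show $-g$, then $v$ shows $-g$.
\end{lemma}

\begin{proof}
Independence holds because the bricks are disjoint. The expected number
of irregular rings in a brick is $(4m+4)\cdot16m\cdot2e^{-2\beta}$.
Condition (b) fails with probability at most $(4m+4)e^{-m/8}$, and (c)
with probability at most $4(m/8)^m/m!\le4e^{-m}$. If $Y$ is Poisson with
mean $15m$, then (d) fails with probability at most
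$2\PP(Y\le8m)\le2e^{8m}\EE e^{-Y}\le2e^{-m}$. This proves \eqref{q}.

Suppose that the interior of an input cell initially has the value $g$.
During the first phase an interior spin can change to $-g$ only if an
adjacent spin equals $-g$. Assume that one of the sites $m,m+1$ changes,
and that $m$ does so first. Then $m-1$ has changed earlier, the first
change of $m-1$ was preceded by a change of $m-2$, and so on down to the
site $1$. This contradicts (c), and the case of $m+1$ is symmetric. So
both sites have the value $g$ at the end of the first phase. During the
second phase, an interval of at least two non-extreme sites with value
$g$ keeps this value, and an adjacent non-extreme site joins it when it
rings. By (d), all non-extreme sites of the brick finally equal $g$.

Suppose now that the interiors of all input cells initially have the
value $-g$. They keep it during the first phase, since every interior
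site is adjacent to another one. By (b), all other sites of the brick
acquire the value $-g$. In the second phase no spin changes.
\end{proof}

Note that nothing was assumed about the spins which are not mentioned
in the lemma. In particular, the output of a faulty gate may be an
arbitrary configuration.

A \emph{wire} from $z$ to $z'$ is a finite circuit in which every vertex
lies on a directed path from the \emph{source} $z$ to the \emph{sink}
$z'$. Given the set of faulty gates and $a=\pm$, we define
\emph{$a$-correct} vertices recursively. The source is $a$-correct. A
gate of sign $a$ is $a$-correct if it is sound and has an $a$-correct
parent. A gate of sign $-a$ is $a$-correct if it is sound and all its
parents are $a$-correct. The wire \emph{works} if its sink is
$a$-correct for both values of $a$. Its \emph{error} at noise level $q$
is the probability that it does not work when the gates are faulty
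independently with probability $q$. The error increases with $q$.
Induction over the layers and Lemma~\ref{gate} give the following fact.

\begin{proposition}\label{transfer}
Let a connected component of the circuit be a wire whose source lies in
the layer $j=0$ and whose error at some level $q\ge q(m,\beta)$ is at
most $\delta$. If the source shows $a$ in the initial configuration,
then the sink shows $a$ with probability at least $1-\delta$.
\end{proposition}

\section{Reliable wires and storage of a bit}\label{s:wires}

It is convenient to draw the vertex $(i,j)$ at the point
$(y,s)=(i/2,j/12)$ of the plane. Every point of $\Z^2$ is then a vertex,
and sources and sinks will always be such integer points. The
\emph{length} of a segment or of a wire is the difference $L$ of the
$s$-coordinates of its ends. Its \emph{slope} is $|\Delta y|/L$. All
distances are measured horizontally, at a fixed $s$.

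Two integer points with slope at most $6$ can be joined by a directed
path within distance $1/2$ of the segment between them: take in every
layer the nearest vertex, breaking ties to the right. We call it a
\emph{bare wire}. Its error is at most $12Lq$. A \emph{chain} is a
sequence of wires in which the sink of each is the source of the next.
It is a wire, and its error is at most the sum of the errors.

Let $L_0\ge10^8$ be a large absolute constant, to be fixed in the proof
of Proposition~\ref{wires}. Set
\begin{equation}\label{delta}
\delta:=24L_0q,\qquad M:=\bigl\lfloor\delta^{-1/2}/10\bigr\rfloor,\qquad
K:=\{-3,-1,1,3\}.
\end{equation}
Throughout this section $q$ is so small that $M\ge400$. A wire is
\emph{good} if its error is at most $\delta$. We need two shapes of wires.
\begin{itemize}
\item A \emph{thin wire} of length $L$ is a good wire lying within
distance $\sqrt L$ of the segment between its ends.
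\item A \emph{pointed wire} of even length $L$ and direction $r\in K$ is
a good wire from $(0,0)$ to $(rL,L)$ lying in the region
\[
|y-rs|\le1+\min\{s,L-s\},
\]
or an integer translate of such a wire.
\end{itemize}
Several pointed wires can start near one point without touching, and
several thin wires can run side by side. Each shape will be built from
shorter wires of both shapes by the following operation.

\begin{lemma}\label{bundle}
Let $z,z'\in\Z^2$, and let $c\ge4$ be even. Assume that pointed wires of
length $c-2$ exist in all four directions. Assume also that there are
four disjoint chains, each consisting of at most $M$ good wires, which
lead from $z+(kc,c)$ to $z'+(kc,-c)$, $k\in K$. Then there is a wire from
$z$ to $z'$ with error at most $\delta/2$. It is contained in the union of
the chains and of the two boxes
\[
z+[-4c,4c]\times[0,c],\qquad z'+[-4c,4c]\times[-c,0].
\]
\end{lemma}

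\begin{proof}
We join $z$ to the four points $z+(2k,2)$ by a tree with $44$ gates. It
zigzags for $12$ layers to $z+(0,1)$ and splits there into two diagonal
branches of $8$ layers. Each branch splits again into two diagonal
branches of $4$ layers. The same tree turned upside down joins the points
$z'+(2k,-2)$ to $z'$. In the second tree we place OR gates at the first
two junctions and an AND gate at the last one.

Join $z+(2k,2)$ to $z+(kc,c)$ by a pointed wire of direction $k$. In
coordinates centered at $z$ it lies in the sector $|y-ks|<s$. These four
sectors are disjoint and contained in $|y|<4s$. In the same way, join
$z'+(kc,-c)$ to $z'+(2k,-2)$ by a pointed wire of direction $-k$.

We have obtained four disjoint routes between the two trees. They fail
independently, each with probability at most $(M+2)\delta$. Suppose that
the $88$ gates of the trees are sound and at most one route fails. Then
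both OR gates are $+$-correct and at least one of them is $-$-correct, so
the whole wire works. Since $M+2\le\delta^{-1/2}/5$, its error is at most
\[
88q+6(M+2)^2\delta^2\le\delta/4+6\delta/25\le\delta/2 .\qedhere
\]
\end{proof}

\begin{proposition}\label{wires}
For every integer $L\ge1$ the following statements hold.
\begin{itemize}
\item[{\rm(A)}] The ends of any segment with integer endpoints, length $L$
and slope at most $5+L^{-1/3}$ are joined by a thin wire.
\item[{\rm(B)}] If $L$ is even, pointed wires of length $L$ exist in all
four directions.
\end{itemize}
\end{proposition}

\begin{proof}
For $L\le L_0$ bare wires have all the required properties. Let $L>L_0$,
and assume (A) and (B) for all smaller lengths.

\medskip
{\it Proof of} (A). Let $z,z'$ be the ends of the segment, and put
$c=2\lfloor\sqrt L/20\rfloor$. Let $I$ be the segment from $z+(0,c)$ to
$z'-(0,c)$. Divide $I$ into $400$ parts whose lengths are integers
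differing by at most one, and round the $y$-coordinates of the division
points down. If $L_0$ is large, each of the resulting segments has length
$L'\in[L/500,L/400]$ and slope at most
\[
(5+L^{-1/3})\frac L{L-2c}+\frac1{L'}
=5+L^{-1/3}+O(L^{-1/2})\le5+(L')^{-1/3}.
\]
By induction we obtain a chain of $400$ thin wires which joins the ends of
$I$. Its distance from $I$ is at most $1+\sqrt L/20$, and this is less than
$c$ if $L_0$ is large. These requirements fix $L_0$.

The translates of the chain by $(kc,0)$, $k\in K$, are therefore disjoint,
and Lemma~\ref{bundle} gives a good wire from $z$ to $z'$. The segment $I$
is within distance $6c$ of the original segment. Hence the four chains and
the two boxes are within distance $10c\le\sqrt L$ of it.

\medskip
{\it Proof of} (B). Fix $r\in K$. For $|a|\le1$ and integer $j\ge0$ put
\begin{gather*}
\rho(s):=\min\{s,L-s\},\qquad f_a(s):=rs+a\rho(s),\\
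z_a(s):=(\lfloor f_a(s)\rfloor,s),\qquad s_j:=10^6\cdot16^j .
\end{gather*}
The function $f_a$ is $4$-Lipschitz, and it is linear on both halves of
$[0,L]$. Let $J$ be the largest index with $s_J<L/2$. Since $L>10^8$, we
have $J\ge1$. Consider the regions
\[
S_{j,a}:=\bigl\{(y,s)\bigm| s_j\le s\le L-s_j,\
|y-f_a(s)|<4^{-j}\rho(s)\bigr\}.
\]
We prove the following claim by downward induction on $j=J,\ldots,0$.

{\em If $|a|\le1-4^{-j}$, then $z_a(s_j)$ is joined to $z_a(L-s_j)$ inside
$S_{j,a}$ by a chain of at most two good wires. If $j<J$, one wire with
error at most $\delta/2$ suffices.}

For $j=J$ we take two thin wires which meet at $z_a(L/2)$. Their slopes are
at most $4$ and their lengths at most $s_{J+1}$. Their distance from the
graph of $f_a$ is at most $1+\sqrt{s_{J+1}}<4^{-J}s_J$, as required.

Let $j<J$. Put $c=10^4\cdot4^j$, so that
\begin{equation}\label{scales}
\sqrt{s_{j+1}}=0.4\,c,\qquad4^{-j}s_j=100\,c .
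\end{equation}
For $k\in K$ let $a_k=a+k4^{-j-1}$. Then $|a_k|\le1-4^{-j-1}$, and the four
regions $S_{j+1,a_k}$ are disjoint subsets of $S_{j,a}$. Each contains a
chain given by the claim for $j+1$. We prolong it at both ends by thin wires
\begin{align*}
&\text{from }z_a(s_j)+(kc,c)\text{ to }z_{a_k}(s_{j+1}),\\
&\text{from }z_{a_k}(L-s_{j+1})\text{ to }z_a(L-s_j)+(kc,-c).
\end{align*}
Let us check that the four wires in the first line exist, are disjoint, and
lie in $S_{j,a}$. The second line is treated symmetrically.

They exist by the induction hypothesis (A), because $c\le s_j/100$ and their
slopes are at most
\[
\frac{4(s_{j+1}-s_j)+3\cdot4^{-j-1}s_{j+1}+3c+1}{s_{j+1}-s_j-c}
\le\frac{72s_j+3c+1}{15s_j-c}<5 .
\]
Consecutive segments are at distance $2c$ at the lower end and, in the same
order, at distance at least $2\cdot4^{-j-1}s_{j+1}-1>2c$ at the upper end.
By \eqref{scales} the wires stay within $0.4c$ of their segments, so they
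are disjoint. Finally, the distance of each segment from the graph of $f_a$
is at most $\frac34\,4^{-j}s+7c+1$ at both ends, and hence in between. The
wire is thus within distance $\frac34\,4^{-j}s+8c<4^{-j}s$ of the graph.

Now Lemma~\ref{bundle} applies to the four prolonged chains. Its boxes are
within distance $8c+1$ of the graph of $f_a$, so they also lie in $S_{j,a}$.
This proves the claim.

Take the wire given by the claim for $j=0$, $a=0$, and add a bare wire of
length $s_0$ at each end. The result joins $(0,0)$ to $(rL,L)$ in the
required region, and its error is at most $\delta/2+24s_0q\le\delta$.
\end{proof}

\begin{theorem}\label{main}
For every $\gamma>0$ there exist $\beta_0<\infty$, a finite interval
$Q\subset\Z$ and a deterministic field $h:\Z\times\R_+\to\{\pm1,\pm3\}$ such
that, for all $\beta\ge\beta_0$, the dynamics \eqref{ising} on $\Z$ has the
following properties.
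\begin{itemize}
\item[{\rm(i)}] $\displaystyle\limsup_{t\to\infty}
\bigl[\PP^+(\si_t(1)=+)-\PP^-(\si_t(1)=+)\bigr]\ge1-\gamma$.
\item[{\rm(ii)}] If $\si=+$ on $Q$ and $\si'=-$ on $Q$, then
$\|\mu_t^\si-\mu_t^{\si'}\|_\TV\ge1-\gamma$ for all $t\ge0$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose first $m$ and then $\beta_0$ so large that $q=q(m,\beta_0)$ gives
$M\ge400$ and $2\delta\le\gamma$. Then $q(m,\beta)\le q$ for all
$\beta\ge\beta_0$.

For $k\ge1$ let $W_k$ be a thin wire from $(4^k,0)$ to $(0,4^k)$. It lies in
the strip $|y+s-4^k|\le2^k$. These strips are disjoint and contained in
$y\ge-s$.

Next, consider pointed wires of direction $-3$ with source $(-10,0)$ and
lengths tending to infinity. They lie in $y\le-9-2s$, so they avoid all
$W_k$. Below any given layer there are only finitely many possibilities for
such a wire. A diagonal argument gives an infinite circuit $W_\infty$ which,
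below every layer, coincides with one of these wires.

Let $h$ be the field of the circuit $W_\infty\cup\bigcup_kW_k$. For the
initial configurations $\pm$, Proposition~\ref{transfer} says that the sink of
$W_k$ shows $\pm$ with probability at least $1-\delta$. This sink has $i=0$,
and the site $1$ is in the interior of $B_0$. This proves (i).

Let $Q=B_{-21}\cup B_{-20}$ be the union of the two cells of the source of
$W_\infty$, and fix $t$. Replace $W_\infty$ by a finite pointed wire which ends
after time $t$ and gives the same field up to time $t$. In the new field the
laws started from $\si$ and $\si'$ are at distance at least $1-2\delta$ at the
time of the sink, by Proposition~\ref{transfer}. The distance at time $t$ is
not smaller, and it is the same for both fields. This proves (ii).
\end{proof}

So far we have used chains of at most $400$ wires. Longer chains give a memory
time whose exponent grows linearly with $\beta$.

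\begin{theorem}\label{lower}
For all sufficiently large $\beta$ and all $n\ge\beta^4$ there is a field with
values in $\{\pm1,\pm3\}$ for which the dynamics \eqref{ising} on
$\{1,\ldots,n\}$ satisfies $\tmem\ge n^{\beta/10}$.
\end{theorem}

\begin{proof}
Take $m=\lceil16\beta\rceil$ and $q=e^{-\beta}$. For large $\beta$ we have
$q(m,\beta)\le q$ and $M\ge e^{\beta/3}$. Let $c_l=4\cdot5^l$. We construct good
wires $U_l$ of length at least $M^l$, with both ends on the axis $y=0$, which lie
in the strip $|y|<c_l$. Let $U_0$ be a bare wire of length $1$. Given $U_l$, form
a chain of $M$ copies of it. Its translates by $(kc_l,0)$, $k\in K$, are
disjoint, and Lemma~\ref{bundle} with $c=c_l$ gives $U_{l+1}$.

The bricks of $U_l$ fit into an interval of $16\cdot5^l(2m+2)$ sites. For
$l=\lceil\frac12\log_5n\rceil$ this number is at most $80(2m+2)\sqrt n\le n$.
After a translation, Proposition~\ref{transfer} gives
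$\|\mu_t^+-\mu_t^-\|_\TV\ge1-2\delta>\frac14$ up to the time of the sink. This
time exceeds $M^l\ge n^{\beta/(6\ln5)}\ge n^{\beta/10}$.
\end{proof}

\section{Upper bound for the memory time}

In this section we consider an arbitrary attractive nearest neighbor system on
$\{1,\ldots,n\}$ which satisfies \eqref{pos}. We use the construction
\eqref{graph} and put $\varkappa=\eps/2$.

Until the proof of Theorem~\ref{upper} we condition on the times and sites of all
rings. The process then consists of updates at fixed sites $x_1,x_2,\ldots$ with
independent uniform marks $u_1,u_2,\ldots$. Whatever the configuration is, the
$i$-th update gives $+$ if $u_i\le\varkappa$, and $-$ if $u_i>1-\varkappa$. Let
$N_0=0$, and let $N_t$ be the first step by which every site has been updated
after step $N_{t-1}$. We call the steps in $(N_{t-1},N_t]$ the $t$-th
\emph{sweep}.

Let $\xi_i\le\zeta_i$ be two copies of the process after step $i$, started from a
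deterministic ordered pair. Denote by $D(t)$ the set of sites where they differ
after step $N_t$. For an ordered pair $(\xi,\zeta)$ and $0\le k\le n$ define the
\emph{hybrids}
\[
R^k(x):=\begin{cases}\zeta(x),&x\le k,\\ \xi(x),&x>k,\end{cases}
\qquad
L^k(x):=\begin{cases}\xi(x),&x\le k,\\ \zeta(x),&x>k.\end{cases}
\]
As $k$ grows, $R^k$ increases from $\xi$ to $\zeta$, and $L^k$ decreases from
$\zeta$ to $\xi$. A hybrid \emph{launched at step $i$} is formed from
$(\xi_i,\zeta_i)$ and then follows the same updates as the pair. The next lemma
is the edge property used in \cite{Gray82}.

\begin{lemma}\label{edge}
An update at $x$ turns the hybrid $R^k$ of a pair into a hybrid $R^{k'}$ of the
updated pair, where $k'=k$ or $\{k,k'\}=\{x-1,x\}$. The same holds for $L^k$.
\end{lemma}

\begin{proof}
If $k\notin\{x-1,x\}$, the neighborhood of $x$ lies on one side of the cut, and
we take $k'=k$. Otherwise the updated hybrid equals $\zeta$ to the left of $x$
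and $\xi$ to the right of $x$. Its new value at $x$ lies between the new values
of $\xi$ and $\zeta$, so it equals one of them.
\end{proof}

\begin{lemma}\label{meeting}
Let $1\le i\le N$ and $x=x_i$. Let $R,L$ be the hybrids $R^x,L^{x-1}$ launched at
step $i$. Then
\begin{multline*}
\varkappa\,\PP\bigl(\xi_{i-1}\ne\zeta_{i-1},\ \zeta_i(x)=+,\ R_N=L_N=\zeta_N\bigr)\\
\le\PP\bigl(\xi_{i-1}\ne\zeta_{i-1},\ \xi_N=\zeta_N\bigr).
\end{multline*}
\end{lemma}

\begin{proof}
We condition on $u_1,\ldots,u_{i-1}$ and on the trajectory
$(\zeta_j,R_j,L_j)_{i\le j\le N}$. These data determine the event on the left,
and we assume that it occurs. The triple at step $i$ is a function of
$\xi_{i-1}$, $\zeta_{i-1}$ and $\zeta_i(x)$. Each later triple is a function of
the preceding one and of the new mark. Hence $u_i,\ldots,u_N$ are conditionally
independent, and each is uniform on the set of values compatible with the
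observed step.

Call a step $j\in(i,N]$ a \emph{meeting} if $R_j(x_j)=L_j(x_j)=+$ and the
restrictions of $R_{j-1}$ and $L_{j-1}$ to the neighborhood of $x_j$ are not
comparable. We also call $i$ a meeting. Let $\nu$ be the last meeting. It is
determined by the data. At step $\nu$ all three processes receive the value $+$,
so every mark in $[0,\varkappa]$ is compatible with this step. Thus
$u_\nu\le\varkappa$ with conditional probability at least $\varkappa$. We show
that in this case
\begin{equation}\label{min}
\xi_j=R_j\wedge L_j,\qquad\nu\le j\le N .
\end{equation}
For $j=N$ this gives $\xi_N=\zeta_N$ and proves the lemma.

Let $j=\nu$. At the site $x_\nu$ both sides of \eqref{min} equal $+$. If $\nu=i$,
they agree at all other sites by the choice of $R$ and $L$. If $\nu>i$, then by
Lemma~\ref{edge} the configurations $R_{\nu-1},L_{\nu-1}$ are hybrids $R^k,L^l$
of $(\xi_{\nu-1},\zeta_{\nu-1})$. Their minimum equals $\xi_{\nu-1}$ outside the
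interval $(l,k]$. The neighborhood of $x_\nu$ contains a site where $R^k>L^l$ and
a site where $R^k<L^l$. The first site is at most $l$ and the second exceeds $k$.
Therefore $l\ge x_\nu-1$ and $k\le x_\nu$, so $(l,k]$ contains no site other than
$x_\nu$. This proves \eqref{min} for $j=\nu$.

Let $j>\nu$ and assume \eqref{min} for $j-1$. If $R_{j-1}$ and $L_{j-1}$ are
comparable on the neighborhood of $x_j$, then $\xi_{j-1}$ coincides there with
the smaller one, and \eqref{min} persists. Otherwise, since $j$ is not a meeting,
$R_j\wedge L_j$ equals $-$ at $x_j$. So does $\xi_j$, which lies below both hybrids.
\end{proof}

For integers $1\le s\le t$, let $Z(s,t)$ be the event that $D(t)\ne\emptyset$ and
every hybrid launched at step $N_s$ coincides at step $N_t$ with $\xi$ or with
$\zeta$.

\begin{lemma}\label{rank}
For $1\le s\le s'$,
\[
\PP\Bigl(\,\bigcup_{t=s}^{s'}Z(s,t)\Bigr)
\le\frac{2n}\varkappa\,\PP\bigl(D(s-1)\ne\emptyset,\ D(s')=\emptyset\bigr).
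\]
\end{lemma}

\begin{proof}
Let $Z(s,t)$ occur. Say that a hybrid \emph{wins} if it equals $\zeta$ at step
$N_t$, and \emph{loses} if it equals $\xi$. Among the hybrids launched at step
$N_s$, let $R^x$ be the winning $R$-hybrid with the smallest index. Then
$1\le x\le n$ and $R^{x-1}$ loses, so $x\in D(s)$. Since $L^x\le L^{x-1}$, one of
the following alternatives holds:
\[
R^x\text{ and }L^{x-1}\text{ win},\qquad\text{or}\qquad
R^{x-1}\text{ and }L^x\text{ lose}.
\]
Let $i=i(x)$ be the last update of $x$ in the $s$-th sweep. Then $\zeta_i(x)=+$
and $\xi_i(x)=-$. By Lemma~\ref{edge}, no cut passes the site $x$ between steps
$i$ and $N_s$. By monotonicity in the index, the same alternative therefore holds
for the hybrids launched at step $i$.

Copies which have become equal stay equal. So the first alternative implies the
event on the left in Lemma~\ref{meeting}, with $i=i(x)$ and $N=N_{s'}$. The second
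implies the same event for the system with all spins reversed. Each of these
events has probability at most
$\varkappa^{-1}\PP(D(s-1)\ne\emptyset,\,D(s')=\emptyset)$. It remains to sum over
$x$ and over the two alternatives.
\end{proof}

Fix an integer $J\ge1$, let $T=2^J$, and define for $w>0$
\[
V(w):=\sup\sum_{t=a}^{a+T}\PP\bigl(0<|D(t)|\le w\bigr).
\]
The supremum is taken over all integers $a\ge0$ and all deterministic ordered
pairs started at step $N_a$. Clearly, $V(w)=0$ for $w<1$.

\begin{proposition}\label{halving}
With $A=8n^2J/\varkappa$ we have $1+V(w)\le A\bigl(1+V(w/2)\bigr)$.
\end{proposition}

\begin{proof}
We estimate the sum for $a=0$. The argument for other $a$ differs only by a shift
of the indices.

Consider the $2n$ ordered pairs $(R^{k-1},R^k)$ and $(L^k,L^{k-1})$ launched at
step $N_s$. Let $Y(s,t)$ be the number of those whose disagreement set at step
$N_t$ has size in $(0,w/2]$. The disagreement sets of the $R$-pairs form a
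partition of $D(t)$, and so do those of the $L$-pairs. If $0<|D(t)|\le w$ and
$Z(s,t)$ fails, one of these partitions has at least two nonempty parts, whence
$Y(s,t)\ge1$. Moreover, for any stopping time $\tau$ with values in
$\{s,\ldots,T\}\cup\{\infty\}$, the Markov property at step $N_\tau$ gives
\begin{equation}\label{markov}
\EE\sum_{\tau\le t\le T}Y(s,t)\le2nV(w/2)\,\PP(\tau<\infty).
\end{equation}

For $0\le j\le J$ divide $\{1,\ldots,T\}$ into consecutive blocks of length $2^j$.
Let $b_j(t)$ be the first element of the block containing $t$, so that $b_0(t)=t$
and $b_J(t)=1$. Every $t\in\{1,\ldots,T\}$ with $0<|D(t)|\le w$ is of at least one
of three kinds.

1) $Z(t,t)$ occurs. By Lemma~\ref{rank}, the expected number of such $t$ is at
most $2n/\varkappa$.

2) $Z(1,t)$ fails. By \eqref{markov} with $s=\tau=1$, the expected number of such
$t$ is at most $2nV(w/2)$.

3) For some $j<J$ the event $Z(b_{j+1}(t),t)$ occurs and $Z(b_j(t),t)$ fails. Then
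$t$ lies in the second half of its block of length $2^{j+1}$. Fix such a block
$[b,b']$, and let $s=b+2^j$. Let $\tau$ be the first $t\in[s,b']$ for which
$Z(b,t)$ occurs, and $\tau=\infty$ if there is none. The number of the times in
question in this block is at most $\sum_{\tau\le t\le T}Y(s,t)$. By \eqref{markov}
and Lemma~\ref{rank}, its expectation is at most
\[
2nV(w/2)\cdot\frac{2n}\varkappa\,
\PP\bigl(D(b-1)\ne\emptyset,\ D(b')=\emptyset\bigr).
\]
For fixed $j$ the events in this formula are disjoint for different blocks.

Summing over $j$ and adding the term $t=0$, we obtain
\[
V(w)\le1+\frac{2n}\varkappa+\Bigl(2n+\frac{4n^2J}\varkappa\Bigr)V(w/2),
\]
which implies the statement.
\end{proof}

\begin{theorem}\label{upper}
Every attractive nearest neighbor spin system on $\{1,\ldots,n\}$ whose rates
satisfy \eqref{pos}, with arbitrary dependence on space and time, has
\[
\tmem\le(2n/\eps)^{24\log_2(2n)} .
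\]
\end{theorem}

\begin{proof}
Put $\ell=\log_2(2n)$ and $\lambda=\log_2(2n/\eps)$, so that $1\le\ell\le\lambda$.
Start $\xi$ and $\zeta$ from the constant configurations $-$ and $+$. Applying
Proposition~\ref{halving} $\lfloor\ell\rfloor$ times, we get
\[
2^J\,\PP\bigl(D(T)\ne\emptyset\bigr)\le V(n)\le A^\ell .
\]
Choose $J=\lceil20\ell\lambda\rceil$. Then
\[
\log_2A\le4\lambda+\log_2(21\lambda^2)\le11\lambda ,
\]
and hence $\PP(D(T)\ne\emptyset)\le1/8$. This bound is uniform in the times and
sites of the rings.

The mean duration of a sweep is at most $n$. So the first $T$ sweeps are completed
by time $8nT$ with probability at least $7/8$. At that time the two extremal copies,
and with them all other copies, coincide with probability at least $3/4$. Therefore
$\tmem\le8nT\le2^{24\ell\lambda}$.
\end{proof}

\begin{remark}
For $\beta$ and $n$ as in Theorem~\ref{lower}, the best memory time of the Ising
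chain over all fields with $|h|\le3$ lies between $n^{\beta/10}$ and
$n^{C(\beta+\log n)}$, where $C$ is an absolute constant. In particular, its
logarithm has the exact order $\beta\log n$ for $\beta^4\le n\le e^\beta$.
\end{remark}

\section{Further developments}

The memory in Theorem~\ref{main} needs no fine tuning. Let us add to $h$ any
deterministic field bounded by $1/2$, for instance a constant one which favors one
of the two signs. The sign of $H$ in \eqref{ising} does not change, and $|H|\ge1/2$.
Lemma~\ref{gate} remains true with $\beta/2$ in place of $\beta$. Hence the theorem
holds for all these fields when $\beta\ge2\beta_0$.

Theorem~\ref{upper} shows that a stretched exponential lifetime, as in Cirel'son's
automaton, is impossible for attractive nearest neighbor spin flips. For fixed
$\beta$ and $n\to\infty$, however, our two bounds do not match. The term $\log n$ in
the exponent comes from the powers of $n$ which are lost at each step of
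Proposition~\ref{halving}. We expect the true order to be polynomial, but we have
not proved it.

Finally, our field depends aperiodically on both space and time. The results say
nothing about a periodic drive of the infinite chain. They also leave open the
positive rates problem for homogeneous two-state nearest neighbor systems which are
not attractive; see \cite{GM} for recent progress on it.

\begin{thebibliography}{99}

\bibitem{BDL} S.~Balasubramanian, M.~Davydova, E.~Lake, A local automaton for the
2D toric code, arXiv:2412.19803.

\bibitem{Cir} B.~S.~Cirel'son, Reliable storage of information in a system of locally
interacting unreliable elements, in: {\it Locally Interacting Systems and Their
Application in Biology}, Lecture Notes in Math. 653, Springer, 1978, 15--30.

\bibitem{FS} R.~Fritschek, R.~F.~Schaefer, Non-reconstruction for every common Boolean
gate on the noisy two-dimensional grid, arXiv:2612.34641.

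\bibitem{Gacs86} P.~G\'acs, Reliable computation with cellular automata,
{\it J. Comput. System Sci.} 32 (1986), 15--78.

\bibitem{Gacs01} P.~G\'acs, Reliable cellular automata with self-organization,
{\it J. Stat. Phys.} 103 (2001), 45--267.

\bibitem{Gla} R.~J.~Glauber, Time-dependent statistics of the Ising model,
{\it J. Math. Phys.} 4 (1963), 294--307.

\bibitem{GM} M.~G{\l}uchowski, G.~Menz, Ergodicity without monotonicity:
patch-positive spin systems, arXiv:2611.17861.

\bibitem{Gray82} L.~F.~Gray, The positive rates problem for attractive nearest
neighbor spin systems on $\Z$, {\it Z. Wahrsch. Verw. Gebiete} 61 (1982), 389--404.

\bibitem{Gray01} L.~F.~Gray, A reader's guide to Gacs's ``positive rates'' paper,
{\it J. Stat. Phys.} 103 (2001), 1--44.

\bibitem{Lig78} T.~M.~Liggett, Attractive nearest neighbor spin systems on the
integers, {\it Ann. Probab.} 6 (1978), 629--636.

\bibitem{Lig85} T.~M.~Liggett, {\it Interacting Particle Systems}, Springer, 1985.

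\bibitem{MMP} A.~Makur, E.~Mossel, Y.~Polyanskiy, Broadcasting on two-dimensional
regular grids, {\it IEEE Trans. Inform. Theory} 68 (2022); arXiv:2010.01390.

\bibitem{McC} W.~F.~McColl, Planar crossovers, {\it IEEE Trans. Comput.} 30 (1981),
223--225.

\bibitem{MS} E.~F.~Moore, C.~E.~Shannon, Reliable circuits using less reliable relays,
{\it J. Franklin Inst.} 262 (1956), 191--208, 281--297.

\bibitem{vN} J.~von Neumann, Probabilistic logics and the synthesis of reliable
organisms from unreliable components, in: {\it Automata Studies}, Princeton Univ.
Press, 1956, 43--98.

\bibitem{SL} C.~Stahl, E.~Lake, Long-lived memory in sliding spin chains,
arXiv:2607.14383.

\bibitem{SLK} C.~Stahl, E.~Lake, V.~Khemani, Brownian ratchets and pumps universally
simulate many-body active dynamics, arXiv:2607.01231.

\bibitem{Val} L.~G.~Valiant, Short monotone formulae for the majority function,
{\it J. Algorithms} 5 (1984), 363--366.

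\end{thebibliography}

\end{document}
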